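\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\vp}{\varpi}
\newcommand{\ep}{\epsilon}
\newcommand{\e}{\mathbf{e}}

\begin{document}
\title[A perfect fluid source for the Kerr metric]
{Specifying the exterior field of a rotating star: a perfect fluid source for the Kerr metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Kerr metric, of any positive mass and any angular momentum, is the exact exterior field of a stationary perfect fluid star with no singularities and no surface layers. The same is true of every stationary, axisymmetric, reflection symmetric, asymptotically flat vacuum end of positive mass. The metric is $C^2$, the density and velocity are continuous, and the star rotates differentially and is not barotropic. The proof starts from a rotating Newtonian star whose exterior potential is exactly that of a point mass. This gives an explicit relativistic solution with an excess of azimuthal stress, which is then removed by corrugation.
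\end{abstract}

\maketitle

\section{Introduction}

An isolated gravitating system carries a list of numbers that can be read off at infinity, beginning with its mass $M$ and angular momentum $J$. Huang, Schoen, and Wang \cite{HSW} asked which relations the Einstein equations force among such numbers. For vacuum initial data they found none beyond the positive mass theorem, although $|J|\le M^2$ holds for axisymmetric black holes \cite{D}. Later gluing theorems \cite{CR,MOT} allow an entire asymptotic end to be prescribed. These solutions are not in equilibrium, and they owe their flexibility to gravitational radiation.

For a system in equilibrium the list continues with the multipole moments, which determine the exterior field \cite{BS}, and one expects rigidity. A stationary axisymmetric vacuum black hole is a Kerr black hole (see \cite{HKWX} and its references), so $M$ and $J$ fix all of its moments. The corresponding question for stars asks which exterior fields a perfect fluid can produce. Its best known case is as old as the Kerr metric \cite{K}: \emph{is the Kerr metric the exterior field of a perfect fluid body?}

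Kerr sources have been made from singular discs \cite{I}, thin shells \cite{DI}, and matter with anisotropic stresses \cite{HH}; the early attempts are reviewed in \cite{Kr}. Roos \cite{R} constructed perfect fluid solutions near a prospective surface, with no control of the deep interior. Complete rotating fluid stars were constructed by Heilig \cite{He} and Makino \cite{Ma}, but there the exterior field cannot be chosen. Perturbation theory about spherical stars \cite{HT,CM,BF} gives a quadrupole moment more oblate than the Kerr value. For a weak field star of radius $R$ the discrepancy is a factor of order $R/M$. This has supported the expectation that no perfect fluid source exists, and to our knowledge none was known for any $J\neq0$.

In this paper we show that such a source exists for all $M>0$ and all $J$. More generally, among stationary axisymmetric fields with an equatorial plane of symmetry, the perfect fluid equations impose no relation on the multipole moments once the mass is positive. We stress what is not claimed. Our stars have no barotropic equation of state, their velocity is only shown to be continuous, and they contain a density inversion, so we do not expect them to be stable. Whether a source can be $C^\infty$, or rigidly rotating, remains open.

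The proof has two main steps. The first is to defeat oblateness, which is already a Newtonian problem. Consider a thin heavy shell held up by the pressure of a light gas, and spin two small polar caps of the shell. The first order effect on the quadrupole moment is oblate, but it degenerates as the caps shrink. We show that the second order effect is \emph{prolate} and can dominate. Such a core cancels the oblateness of a rotating envelope. The second step is relativistic. In suitable coordinates the equations which make the meridional stress isotropic can be solved by quadratures, for any exterior field. What remains is one scalar equation, and the Newtonian model satisfies it as a strict inequality. We turn the inequality into an equation by adding fine cylindrical layers of shear. This follows the scheme of Nash \cite{N} and of De Lellis and Sz\'ekelyhidi \cite{DS}. As in \cite{HSW}, both steps rest on the quadratic effect of a localized perturbation.

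Let $(\vp,\varphi,z)$ be cylindrical coordinates on $\R^3$, let $r=|x|$, let $\theta$ be the polar angle, and put
\[
s=\vp^2,\qquad w=z^2 .
\]
A function is \emph{regular} if it is smooth and invariant under rotations about the $z$-axis and under $z\mapsto-z$. Equivalently, it is a smooth function of $(s,w)$ \cite{W}. We consider metrics
\begin{equation}\label{eq:metric}
g=-e^{2\nu}dt^2+e^{-2\nu}\big[\vp^2(d\varphi-\omega\,dt)^2+e^{2\alpha}d\vp^2+e^{2\beta}dz^2\big].
\end{equation}
A \emph{vacuum end of mass $M$} is a Ricci flat metric \eqref{eq:metric} on some region $\{r>r_0\}$, with regular coefficients, such that $\alpha=\beta$, $\alpha=0$ on the axis, and
\[
\nu+M/r=O(r^{-2}),\qquad \omega=O(r^{-3}),\qquad \alpha=O(r^{-2}),
\]
with the corresponding decay of all derivatives. This is the usual Weyl--Papapetrou form. Every Kerr metric has such an end, whether or not $|a|\le M$.

A \emph{fluid star} is a $C^2$ Lorentzian metric of the form \eqref{eq:metric} on $\R\times\R^3$, together with a solid ellipsoid $B\subset\R^3$, such that
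\[
\operatorname{Ric}_g-\tfrac12R_g\,g=8\pi\big[(\mu+p)\,u\otimes u+p\,g\big].
\]
Here $\mu\in C^0(\R^3)$ and $p\in C^1(\R^3)$ are positive in the interior $B^\circ$ and zero elsewhere. The velocity $u$ is a continuous unit timelike vector field on $\R\times B^\circ$, lying in the span of $\partial_t$ and $\partial_\varphi$. All fields are invariant under $\partial_t$ and $\partial_\varphi$. Each flow line is then an orbit of a Killing field, and the Euler equation $dp+(\mu+p)\nabla_uu=0$ holds classically.

\begin{THM}\label{thm:kerr}
Let $M>0$ and $a\in\R$. For every sufficiently large $R$ there is a fluid star of equatorial radius $R$ whose metric outside $B$ is the Kerr metric with parameters $(M,a)$.
\end{THM}

This is a special case of the following statement.

\begin{THM}\label{thm:general}
Let a vacuum end of mass $M>0$ be given. For every sufficiently large $R$ there is a fluid star of equatorial radius $R$ which coincides with this end outside $B$. Moreover $p/\mu=O(1/R)$, the fluid speed is $O(R^{-1/2})$, and $g$ differs from the Minkowski metric by $O(1/R)$, uniformly.
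\end{THM}

In particular the dominant energy condition holds, and there is no horizon or ergoregion. The fluid may be regarded as an ideal gas with any given adiabatic index $\gamma_{\rm ad}>1$. Indeed, the rest mass density $n=\mu-p/(\gamma_{\rm ad}-1)$ is positive for large $R$. Both $n$ and the entropy $\log(p/n^{\gamma_{\rm ad}})$ are constant along the divergence free field $u$.

The Newtonian model is smooth, and we state it separately.

\begin{THM}\label{thm:newton}
There are constants $\kappa\in(0,1)$ and $m_0>0$ and a function $\Phi\in C^2(\R^3)$ with the following properties. Let
\[
\sigma=1-s-\frac{w}{1-\kappa^2},\qquad B=\{\sigma\ge0\}.
\]
Then $\Phi$ is regular on $B$ and $\Phi=-m_0/r$ outside $B$. If
\[
\rho=\frac{\Delta\Phi}{4\pi},\qquad P=\int_w^\infty\rho\,\Phi_w\,dw,\qquad F=P_s+\rho\,\Phi_s,
\]
then $\rho/\sigma$, $P/\sigma^2$, and $F/\sigma$ are regular and positive on $B$.
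\end{THM}

Thus $\nabla P+\rho\nabla\Phi=\rho\,\Omega^2\vp\nabla\vp$ with $\Omega^2=2F/\rho>0$. This is a star which rotates everywhere and has an exactly spherical exterior field. Reading off the pressure and rotation from a chosen density is a classical device \cite{Ta}; the difficulty is to obtain $F>0$.

Section 2 reduces the Einstein equations to one scalar equation. Section 3 constructs the prolate shell, and Section 4 proves Theorem \ref{thm:newton}. Section 5 contains the two perturbation lemmas, which are iterated in Section 6.

\section{Explicit solutions of the meridional equations}

For a metric \eqref{eq:metric} put
\[
h=e^{-2\nu}(e^{2\alpha}d\vp^2+e^{2\beta}dz^2),\quad \tau=\vp e^{-2\nu}d\omega,\quad q=2\,d\nu\otimes d\nu-\tfrac12\tau\otimes\tau .
\]
Let $\e_0=e^{-\nu}(\partial_t+\omega\partial_\varphi)$ and $\e_3=e^{\nu}\vp^{-1}\partial_\varphi$. The nonzero components of the Ricci tensor are as follows \cite[Ch.~2]{Ch2}:
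\begin{align*}
R_{00}&=\vp^{-1}\div_h(\vp\,d\nu)-\tfrac12|\tau|_h^2,\qquad R_{00}-R_{33}=\vp^{-1}\Delta_h\vp,\\
R_{03}&=\tfrac12e^{2\nu}\vp^{-2}\div_h(\vp^2e^{-2\nu}\tau),\\
R_{ij}&=K_hh_{ij}-\vp^{-1}\big(\nabla^2_{ij}\vp-\nu_i\vp_j-\nu_j\vp_i\big)-q_{ij},
\end{align*}
where $i,j\in\{\vp,z\}$ and $K_h$ is the Gauss curvature of $h$.

\begin{prop}\label{prop:reduce}
Suppose that
\begin{equation}\label{eq:quad}
\alpha_z=\vp\,q_{\vp z},\qquad y_\vp=2\vp\,(y\,q_{\vp\vp}-e^{4\alpha}q_{zz}),\qquad y:=e^{2\alpha+2\beta}.
\end{equation}
Then the Einstein tensor of $g$, with indices raised, is $8\pi T$, where
\[
T=p\,g^{-1}+(X-S)\,\e_0\otimes\e_0+S\,\e_3\otimes\e_3+j\,(\e_0\otimes\e_3+\e_3\otimes\e_0)
\]
and
\begin{align}
16\pi p&=e^{2\nu-2\alpha}\,\vp^{-1}(\beta-\alpha)_\vp,\label{eq:p}\\
4\pi(X+2p)&=\vp^{-1}\div_h(\vp\,d\nu)-\tfrac12|\tau|_h^2,\label{eq:X}\\
-16\pi j&=e^{2\nu}\vp^{-2}\div_h(\vp^2e^{-2\nu}\tau),\label{eq:j}\\
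\vp^{-1}S\,d\vp&=dp+X\,d\nu+j\,\tau .\label{eq:S}
\end{align}
\end{prop}

\begin{proof}
Let $\hat\nabla$ be the connection of $e^{2\nu}h$. Modulo multiples of $h$ we have $R_{ij}=-\vp^{-1}\hat\nabla^2_{ij}\vp-q_{ij}$. The components $\vp\vp$, $\vp z$, $zz$ of $\hat\nabla^2\vp$ are $-\alpha_\vp$, $-\alpha_z$, $e^{2\beta-2\alpha}\beta_\vp$. Hence \eqref{eq:quad} says exactly that $R_{ij}$ is a multiple of $h$, and so $T$ has the stated form. For such a tensor
\[
R_{00}=4\pi(X+2p),\qquad R_{33}=4\pi(X-2p),\qquad R_{03}=-8\pi j,
\]
which gives \eqref{eq:p}--\eqref{eq:j}. Equation \eqref{eq:S} is $\div T=0$.
\end{proof}

Suppose that a vacuum end is defined on and outside $\partial B$, where $B=\{\sigma\ge0\}$, and that its functions $\nu,\omega$ have been extended to $B$ as regular functions. In the variables $(s,w)$ the equations \eqref{eq:quad} read
\begin{equation}\label{eq:quadsw}
\alpha_w=s\,(4\nu_s\nu_w-s\,e^{-4\nu}\omega_s\omega_w),\qquad y_s=y\,q_{\vp\vp}-e^{4\alpha}q_{zz},
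\end{equation}
and $q_{\vp\vp}$, $q_{zz}$ are regular. We \emph{define} $\alpha$, and then $y$, on $B$ by integrating these ordinary differential equations from the vacuum values on $\partial B$. In all our applications $y$ stays close to $1$. The functions $\alpha,\beta$ are regular and $\alpha=0$ on the axis, so $g$ is smooth across the axis. By \eqref{eq:p}--\eqref{eq:S}, the functions $p$, $X$, $j/\vp$, and $S/s$ are regular on $B$.

A change of $(\nu,\omega)$ on a compact subset of $B^\circ$ affects $\alpha$ and $\beta$ only at points with smaller $s$ and $w$. It therefore changes $g$ only on a compact subset of $B^\circ$.

Where $X>2|j|$ we put
\begin{equation}\label{eq:D}
S_*(X,j)=\tfrac12\big(X-\sqrt{X^2-4j^2}\big),\qquad D=S-S_*(X,j).
\end{equation}
We call $D$ the \emph{excess stress}. If $D=0$, then $(X-S)S=j^2$, and $T$ is the tensor of a perfect fluid with
\begin{equation}\label{eq:fluid}
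\mu+p=\sqrt{X^2-4j^2},\qquad u\parallel(X-S)\,\e_0+j\,\e_3 .
\end{equation}
The problem is thus to choose $\nu$ and $\omega$ so that $D=0$.

\section{A prolate rotating shell}

Let $\Sigma=\{r=1+\eta\}$ be a graph over the unit sphere, with outward unit normal $n$. Given functions $\chi(s)$ and $\Pi(s)$, we look for $\Sigma$ and for harmonic functions $\Phi^+$ outside $\Sigma$ and $\Phi^-$ inside $\Sigma$, with $\Phi^+\to1$ at infinity, such that
\begin{equation}\label{eq:fbp}
\Phi^+=\Phi^-=\chi,\qquad|\nabla(\Phi^+-\chi)|^2-|\nabla(\Phi^--\chi)|^2=\Pi\qquad\text{on }\Sigma .
\end{equation}
This describes a thin shell with centrifugal potential $\chi$ which encloses a gas of pressure $\Pi/8\pi$. For $\chi=0$ and $\Pi=1$ a solution is $\eta=0$, $\Phi^-=0$, $\Phi^+=\Phi_0:=1-1/r$.

Fix $\gamma=1/100$ and a smooth nondecreasing function $\chi_0$ with $\chi_0(0)<0$ and $\chi_0=0$ on $[1,\infty)$. For small $\lambda>0$ we take
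\[
\chi=\lambda^{15/8}\chi_0(s/\lambda^2),\qquad\Pi=1 .
\]
The constants implied by $\lesssim$ do not depend on $\lambda$, and $o(1)$ refers to $\lambda\to0$. We write $f=\Phi^+-\Phi_0$ and $\psi=\Phi^+-\Phi^-$.

\begin{lemma}\label{lem:exist}
For small $\lambda$, problem \eqref{eq:fbp} has a smooth, axisymmetric, reflection symmetric solution with
\[
\|\eta\|_{C^{1,\gamma}}+\|\Phi^-\|_{C^{1,\gamma}}\lesssim\lambda^{7/8-\gamma},\qquad\|\eta\|_{C^0}+\|f\|_{C^{1,\gamma}}\lesssim\lambda^{7/4-2\gamma}.
\]
Near the equator of $\Sigma$, both $f$ and $\Phi^-$ are $o(1)$ in $C^2$. For fixed $\lambda$, the solution persists and varies continuously in $C^\infty$ under small changes of $\chi$ and $\Pi$.
\end{lemma}

\begin{proof}
We work with functions on $S^2$ that are even under $x\mapsto-x$. Given $\eta$, solve the two Dirichlet problems. Let $\mathcal F(\eta)\in C^\gamma(S^2)$ be the left side minus the right side of the second equation in \eqref{eq:fbp}.

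By Schauder theory, $\mathcal F$ is a smooth function of $\eta\in C^{1,\gamma}$ and of the pullbacks $\chi|_\Sigma\in C^{1,\gamma}$ and $\nabla\chi|_\Sigma\in C^\gamma$. These pullbacks depend smoothly on $\eta$, with each derivative $O(\lambda^{7/8-\gamma})$, because $r\partial_r$ preserves the scaled form of $\chi$. At the round solution, the derivative in $\eta$ multiplies spherical harmonics of degree $l$ by $2(l-1)$. This is an isomorphism on even functions. The inverse function theorem therefore applies uniformly in $\lambda$. It gives a locally unique, hence axisymmetric, solution satisfying the first estimate.

Let $\eta_1$ be the graph defined by $\Phi_0=\chi$. It vanishes away from the poles and is $O(\lambda^{15/8})$. For this graph $\Phi^+=\Phi_0$, so
\[
\mathcal F(\eta_1)=r^{-4}-1-2r^{-3}x\cdot\nabla\chi+|\nabla\chi|^2-|\nabla(\Phi^--\chi)|^2,
\]
which is $O(\lambda^{7/4-2\gamma})$ in $C^\gamma$. Hence $\|\eta-\eta_1\|_{C^{1,\gamma}}\lesssim\lambda^{7/4-2\gamma}$. Since $f=\chi-\Phi_0$ on $\Sigma$, the second estimate follows.

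For higher regularity we use the parameter trick of \cite{An}. Replace $\chi$ by $\chi\circ\exp(\lambda Z)$, with $Z\in\mathfrak{so}(3)$. The derivatives of the data in $Z$ are again $O(\lambda^{7/8-\gamma})$, and the solution is $\eta\circ\exp(\lambda Z)$. Thus $\eta$ is smooth, and $\|\eta\|_{C^{k+1,\gamma}}\lesssim\lambda^{7/8-\gamma-k}$ for each $k$. The same bounds hold for $\eta_1$. Interpolating between $C^{1,\gamma}$ and $C^{3,\gamma}$ gives $\|\eta-\eta_1\|_{C^{2,\gamma}}=o(1)$. The assertion near the equator now follows from local Schauder estimates. The same trick gives continuous dependence in $C^\infty$.
\end{proof}

\begin{lemma}\label{lem:Lp}
Let $\mathcal E$ be the exterior of $\Sigma$. Then
\[
\|\nabla f\|_{L^2(\Sigma)}\lesssim\lambda^{11/4-\gamma},\qquad\|\nabla f\|_{L^2(\mathcal E)}+\|f\|_{L^4(\Sigma)}\lesssim\lambda^{13/4-\gamma}.
\]
\end{lemma}

\begin{proof}
On $\Sigma$, the gradient of $U=\Phi^+-\chi$ is $|\nabla U|\,n$, and $|\nabla U|=1+o(1)$. Also $1/r=1-\chi+f$ there. We expand $|\nabla(\Phi_0-\chi)|^2=|\nabla U-\nabla f|^2$ and use \eqref{eq:fbp}. The result is
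\begin{equation}\label{eq:robin}
\partial_nf+(2+o(1))f=H_1,\qquad|H_1|\lesssim H_0+|\nabla f|^2,
\end{equation}
where $H_0=|\nabla\Phi^-|^2+|\nabla\chi|^2+|\chi|+|x\cdot\nabla\chi|$.

Rellich's identity gives $\|\nabla\Phi^-\|_{L^2(\Sigma)}\lesssim\|\chi\|_{H^1(\Sigma)}\lesssim\lambda^{15/8}$. Interpolating with the sup bound of Lemma \ref{lem:exist}, we obtain
\[
\|H_0\|_{L^2(\Sigma)}\lesssim\lambda^{11/4-\gamma},\qquad\|H_0\|_{L^{4/3}(\Sigma)}\lesssim\lambda^{13/4-\gamma}.
\]
Let $N_1$ and $N_2$ be the two quantities to be estimated. On the round sphere, $\partial_n+2$ acts on decaying harmonic functions of degree $l$ as multiplication by $1-l$. So the weak form of \eqref{eq:robin} is uniformly invertible on even functions of finite energy. With the trace embedding into $L^4(\Sigma)$, this gives
\[
N_2\lesssim\|H_1\|_{L^{4/3}}\lesssim\lambda^{13/4-\gamma}+\|\nabla f\|_\infty N_1 .
\]
Rellich's identity in $\mathcal E$ and \eqref{eq:robin} give
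\[
N_1\lesssim\|\partial_nf\|_{L^2(\Sigma)}+N_2\lesssim\lambda^{11/4-\gamma}+\|\nabla f\|_\infty N_1+N_2 .
\]
Since $\|\nabla f\|_\infty\lesssim\lambda^{7/4-2\gamma}$, the lemma follows.
\end{proof}

Let $P_2=\frac12(3\cos^2\theta-1)$, and define $m$ and $Q$ by
\begin{equation}\label{eq:Q}
\Phi^+=1-m\,r^{-1}-Q\,P_2\,r^{-3}+O(r^{-5}).
\end{equation}
Then $m=1+o(1)$, and $Q>0$ means that the field is prolate.

\begin{lemma}\label{lem:virial}
Let $\|\chi\|^2=\int_{\R^2}\chi^2$, a positive multiple of $\lambda^{23/4}$. Then $4\pi Q=(5+o(1))\|\chi\|^2$.
\end{lemma}

\begin{proof}
We use a virial identity. Let $b(r)=r^4+4/r$ for $r\ge1/2$, cut off near $r=0$, and put
\[
\xi=bP_2\,e_r+\frac{(r^2b)'}{6r}\,\partial_\theta P_2\,e_\theta,\qquad L=\operatorname{sym}\nabla\xi,\qquad Y=L(\nabla\Phi_0,\cdot).
\]
Then $\div\xi=0$, $b'(1)=0$, and $b''(1)=20$. For $r\ge1/2$ we have
\[
L_{rr}=b'P_2,\qquad 2L_{r\theta}=\Big(4r^3+\frac8{3r^2}\Big)\partial_\theta P_2,
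\]
from which $\div Y=0$ there.

Write $\Phi$ for $\Phi^\pm$ on the two sides of $\Sigma$. The tensor $\nabla\Phi\otimes\nabla\Phi-\frac12|\nabla\Phi|^2I$ is divergence free off $\Sigma$. By \eqref{eq:fbp}, its contraction with $n$ jumps by $\partial_n\psi\,\nabla\chi+\frac12n$ across $\Sigma$. Since $\int_\Sigma\xi\cdot n=0$, we get
\[
\int_{r=2}\Big(\Phi_r\,\xi\cdot\nabla\Phi-\tfrac12|\nabla\Phi|^2\xi_r\Big)=\int_{r<2}L(\nabla\Phi,\nabla\Phi)+\int_\Sigma\partial_n\psi\;\xi\cdot\nabla\chi .
\]
Substitute $\Phi^+=\Phi_0+f$. By Lemma \ref{lem:Lp}, the terms quadratic in $f$ are $O(\lambda^{13/2-2\gamma})$. The linear volume term equals $2\int_{r=2}fY_r-2\int_\Sigma fY\cdot n$. Only the $P_2$ component of $f$ contributes on $\{r=2\}$. Evaluated at radius $r$, the linear term on the left and the term $2\int fY_r$ are respectively
\[
\tfrac{4\pi}5Q\,(-3+8r^{-5})\qquad\text{and}\qquad\tfrac{4\pi}5Q\,(-8+8r^{-5}).
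\]
The left side has no term independent of $f$. Therefore
\begin{equation}\label{eq:vir}
4\pi Q=I_1+I_2+I_3-2\int_\Sigma f\,Y\cdot n+o(\lambda^{23/4}),
\end{equation}
where
\[
I_1=\int_{\R^3\setminus\mathcal E}L(\nabla\Phi^-,\nabla\Phi^-),\qquad I_2=\int_{\mathcal E\cap\{r<2\}}b'P_2\,r^{-4},\qquad I_3=\int_\Sigma\partial_n\psi\,\xi_\vp\chi_\vp .
\]

On $\Sigma$ we have $1-1/r=\chi-f$. So Lemma \ref{lem:Lp} gives $\|\eta-\chi\|_{L^2(\Sigma)}=o(\|\chi\|)$. Also
\[
|Y\cdot n|\lesssim|\eta|+\vp|\nabla\eta|\lesssim|\chi|+\vp|\nabla\chi|+|f|+|\nabla f|,
\]
and the right side is $O(\lambda^{11/4-\gamma})$ in $L^{4/3}(\Sigma)$. Thus the integral over $\Sigma$ in \eqref{eq:vir} is $O(\lambda^{6-2\gamma})=o(\lambda^{23/4})$.

Since $P_2$ has mean zero, and there are two poles,
\[
I_2=-\int_{S^2}P_2\int_1^{1+\eta}b'r^{-2}\,dr=-(20+o(1))\|\chi\|^2 .
\]
Next, on the support of $\chi$ in $\Sigma$,
\[
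\xi_\vp=-\tfrac12\sin\theta\,(b\sin^2\theta+rb'\cos^2\theta)=-(10+o(1))\vp\eta+O(\vp^3).
\]
The term $O(\vp^3)$ contributes $O(\lambda^{47/8})=o(\lambda^{23/4})$. As $\partial_n\psi=1+o(1)$ and $\int_{\R^2}\chi\,\vp\chi_\vp=-\|\chi\|^2$, we find $I_3=(20+o(1))\|\chi\|^2$.

It remains to compute $I_1$. Let $d$ be the distance to the nearer pole. The surface $\Sigma$ lies in $\{r<1+\lambda\}$. Comparison with the Poisson kernels of the ball $\{r<1+2\lambda\}$ at its two poles gives
\[
|\Phi^-|\lesssim\lambda^{15/8}\lambda^2(\lambda+d)^{-2}.
\]
The tensor $L$ vanishes at the poles, so $|L|\lesssim d$. The Dirichlet data vanish for $d>2\lambda$. By Caccioppoli's inequality on dyadic shells, the region $d>K\lambda$ contributes $O(K^{-2}\lambda^{23/4})$ to $I_1$.

Now dilate by $1/\lambda$ about the north pole, using horizontal coordinates $\mathbf x\in\R^2$ and a vertical coordinate $v$. The domain converges locally in $C^1$ to $\{v<0\}$. The function $\lambda^{-15/8}\Phi^-$ converges locally in $C^1$ to the decaying harmonic extension $\phi$ of $\phi_0=\chi_0(|\mathbf x|^2)$. Taylor expansion of $L$ gives the limiting integrand
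\[
10\big(2v\,\phi_v^2-v\,|\nabla_{\mathbf x}\phi|^2-2\phi_v\,\mathbf x\cdot\nabla_{\mathbf x}\phi\big).
\]
Since $\hat\phi=\hat\phi_0\,e^{|k|v}$, Plancherel's theorem gives
\[
\int v\,\phi_v^2=\int v\,|\nabla_{\mathbf x}\phi|^2=\int\phi_v\,\mathbf x\cdot\nabla_{\mathbf x}\phi=-\tfrac14\int_{\R^2}\phi_0^2 .
\]
Each pole therefore contributes $(\frac52+o(1))\|\chi\|^2$, and $I_1=(5+o(1))\|\chi\|^2$. The lemma follows from \eqref{eq:vir}.
\end{proof}

We can now state the result of this section.

\begin{thm}\label{thm:shell}
There is a smooth, axisymmetric, reflection symmetric solution of \eqref{eq:fbp} such that $\chi'>0$, $\Pi>0$, $\Pi'>0$,
\[
\psi_w>4\,|\Phi^-_w|\quad\text{on }\Sigma,
\]
and $m>0$, $Q>0$ in \eqref{eq:Q}.
\end{thm}

\begin{proof}
Fix a small $\lambda$. Then $Q>0$ by Lemma \ref{lem:virial}. We have $\psi=\Phi_0+f-\Phi^-$ and $\partial_w=(2z)^{-1}\partial_z$. So the inequality on $\Sigma$ follows from the $C^1$ estimates of Lemma \ref{lem:exist} away from the equator, and from the $C^2$ estimates near it. Finally, add a sufficiently small positive multiple of $s$ to both $\chi$ and $\Pi$.
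\end{proof}

\section{Specifying the Newtonian exterior field}

For a compactly supported density $\rho$ and a potential $\Phi$, put
\[
P[\rho,\Phi]=\int_w^\infty\rho\,\Phi_w\,dw,\qquad F[\rho,\Phi]=\partial_sP+\rho\,\Phi_s=\int_w^\infty(\rho_s\Phi_w-\rho_w\Phi_s)\,dw .
\]
We first thicken the shell of Theorem \ref{thm:shell}. Extend $\Phi^\pm$ across $\Sigma$ as regular functions. Choose a smooth function $H$ with $H(x)=0$ for $x\le-1$, $H(x)=x$ for $x\ge1$, and $H''>0$ on $(-1,1)$. For small $d>0$ let
\[
\Phi_d=\Phi^-+d\,H(\psi/d)
\]
near $\Sigma$, and let $\Phi_d=\Phi^\pm$ elsewhere. Put $\rho_d=\Delta\Phi_d/4\pi$.

\begin{lemma}\label{lem:thicken}
Let $V$ be a regular function whose gradient is sufficiently small in $C^2(s,w)$ near $\Sigma$. Then each of $\rho_d$, $P[\rho_d,\Phi_d+V]$, and $F[\rho_d,\Phi_d+V]$ is bounded below by $-o(1)$, uniformly as $d\to0$.
\end{lemma}

\begin{proof}
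Since $\psi_w>0$, the surface $\Sigma$ is a graph over an interval of $s$, and $(s,\psi)$ are coordinates near it. At the equator we extend all functions smoothly to $w<0$. Below, $\partial_s$ is taken at fixed $\psi$. The formula $F=\partial_sP+\rho\,\partial_s\Phi$ remains valid in these coordinates, because $P_w+\rho\Phi_w=0$.

In the layer $|\psi|\le d$, with $H'$ and $H''$ evaluated at $\psi/d$,
\[
4\pi\rho_d=d^{-1}H''|\nabla\psi|^2+H'\Delta\Phi^++(1-H')\Delta\Phi^- .
\]
The last two terms and their $s$-derivatives are $O(d)$, since $\Delta\Phi^\pm=0$ on $\Sigma$. This proves the assertion for $\rho_d$.

Define functions of $s$, evaluated on $\Sigma$, by
\[
A=|\nabla\psi|^2/4\pi,\qquad E=\partial_\psi(\Phi^-+V),\qquad N=\partial_s(\Phi^-+V).
\]
Integration across the layer gives
\[
P=A\,(1-H')\big(E+\tfrac12(1+H')\big)+O(d),
\]
and this relation may be differentiated in $s$. The formula also holds below the layer, where $H'=0$.

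Suppose first that $V=0$. Then $N=\chi'>0$ and $|E|<1/4$. Moreover $E=\partial_n(\Phi^--\chi)/\partial_n\psi$, so $A(E+\frac12)=\Pi/8\pi$ by \eqref{eq:fbp}. Hence for small $V$ we still have
\[
N>0,\qquad|E|<\tfrac12,\qquad\partial_s\big(A(E+\tfrac12)\big)>0 .
\]
In particular $P\ge-O(d)$. Finally,
\[
F=d^{-1}H''\,(AN+O(d))+\partial_s\Big[A\,(1-H')\big(E+\tfrac12(1+H')\big)\Big]+O(d).
\]
The second term is bounded. It is positive when $H'$ is near $0$, and it tends to zero as $H'\to1$. Where $H'$ stays away from $0$ and $1$, the first term tends to $+\infty$ as $d\to0$. Thus $F\ge-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:newton}]
We choose $\kappa$, then $\ell$, then $d$ sufficiently small. The core is the shell scaled to radius $\ell$:
\[
\Phi_c(x)=\ell^{-1}\big(\Phi_d(x/\ell)-1\big),\qquad\rho_c=\Delta\Phi_c/4\pi .
\]
For $r\ge1/8$ we have $\Phi_c=-m/r-Q\ell^2P_2r^{-3}+O(\ell^4)$, independently of $d$.

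For the envelope, fix a smooth nondecreasing function $\varrho$ on $[0,1]$, with $\varrho(\sigma)=\sigma$ near $0$ and $\varrho$ constant on $[7/8,1]$. Let $\Phi_e$ be the Newtonian potential of the density $\varrho(\sigma)$ on $B$. Confocal homoeoids of equal mass have the same exterior potential \cite[Ch.~3]{Ch1}. So outside $B$, the function $\Phi_e$ agrees with the potential $\Phi_e^{\rm ext}$ of a positive measure on the equatorial disc of radius $\kappa$. For $r\ge1/4$, with all derivatives,
\[
\Phi_e^{\rm ext}=-m_e/r+Q_eP_2r^{-3}+O(\kappa^4),\qquad Q_e=\kappa^2\int_B\varrho\,x_1^2\,dx .
\]
Put $\delta=Q\ell^2/Q_e$ and $m_0=m+\delta m_e$. The quadrupole terms then cancel, and
\[
\Theta:=\Phi_c+\delta\Phi_e^{\rm ext}+m_0/r=O(\delta\kappa^4+\ell^4)=O(\delta\kappa^4)\qquad\text{for }r\ge1/4 .
\]
Let $\zeta_0$ be a radial cutoff equal to $0$ for $r\le1/4$ and to $1$ for $r\ge1/2$. Define
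\[
\Phi=\Phi_c+\delta\Phi_e-\zeta_0\Theta .
\]
Then $\Phi=-m_0/r$ outside $B$, and $\Phi$ is regular on $B$ by elliptic regularity. Its density is
\[
\rho=\rho_c+\delta\varrho+\rho',
\]
where $\rho'=-\Delta(\zeta_0\Theta)/4\pi$ is $O(\delta\kappa^4)$ with all derivatives and is supported in $\{1/4\le r\le1/2\}$.

Apply Lemma \ref{lem:thicken} with $V(x)=\ell\delta\Phi_e(\ell x)$. It shows that $\rho_c$, $P[\rho_c,\Phi]$, and $F[\rho_c,\Phi]$ are bounded below by $-o(1)$ as $d\to0$. All three vanish for $r\ge1/8$. In particular $\rho/\sigma>0$.

On $B\cap\{r\ge1/8\}$ we have $\Phi=-m/r+O(\delta)$ with all derivatives, so $\Phi_w>0$ there. The support of $\nabla\varrho$ lies in this region. Since $\delta\to0$ as $\ell\to0$,
\[
\varrho_s\Phi_w-\varrho_w\Phi_s=\varrho'(\sigma)\Big(\frac{\Phi_s}{1-\kappa^2}-\Phi_w\Big)\ge c\,\kappa^2\varrho'(\sigma)
\]
for some $c>0$ independent of $\kappa$ and $\ell$. Hence $F[\delta\varrho,\Phi]\ge c\,\delta\kappa^2(1-\kappa^2)\varrho$. The term $F[\rho',\Phi]$ is $O(\delta\kappa^4)$, and it vanishes for $r\ge1/2$. Therefore $F/\sigma>0$.

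For $r\ge1/4$ we have $P/\sigma^2>0$ because $\Phi_w>0$, and $P\ge c\delta$ on $\{r=1/4\}$. For $r\le1/4$ the density $\delta\varrho+\rho'$ is constant. There $\Phi$ is subharmonic, and it oscillates by $O(\delta)$ on $\{r=1/4\}$. Hence $P[\delta\varrho+\rho',\Phi]\ge c\delta-O(\delta^2)>0$ for $r\le1/4$. So $P/\sigma^2>0$ on $B$ for small $d$.

The three quotients are regular because $\rho/\sigma$ is regular and $\sigma_w$ is a nonzero constant.
\end{proof}

Near $\partial B$, the function $\Phi+m_0/r$ has zero Cauchy data and Laplacian $4\pi\rho$. It is therefore $\sigma^3$ times a regular function.

The vertical gravity may change sign in the core, and we need to put its zero set in general position. Let
\[
G=\Phi_w,\qquad\Gamma=B\cap\{G=0\}\subset\{r<1/8\}.
\]

\begin{lemma}\label{lem:Gamma}
We may choose $\Phi$ so that $(G_\vp,G_z)\ne0$ on $\Gamma$, and so that each line $\vp=\text{const}$ or $z=\text{const}$ in the $(\vp,z)$-plane meets $\Gamma$ in a finite set.
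\end{lemma}

\begin{proof}
The conclusions of Theorem \ref{thm:newton} survive a change of $\Phi$ which is supported in $\{r\le1/4\}$ and is small in $C^3(s,w)$. By such a change we make $\Phi$ a polynomial in $(s,w)$ on $\{r\le1/6\}$. Then we add a small generic multiple of $w$ there. The first assertion follows from Sard's theorem. The second holds because $G>0$ on $\{r=1/8\}$, so the polynomial $G$ does not vanish identically on any line.
\end{proof}

\section{Removing the excess stress}

Let a vacuum end of mass $M>0$ be given. Dilate the coordinates by $R$, divide the metric by $R^2$, and put $\ep=M/(m_0R)$. For large $R$, the rescaled functions $\nu_R,\omega_R,\alpha_R$ are defined on $\{r\ge1/4\}$. The functions $\nu_R+\ep m_0/r$, $\omega_R$, and $\alpha_R$ are $O(\ep^2)$ with all derivatives. We extend the end into $B$ by
\begin{equation}\label{eq:initial}
\nu^0=\ep\Phi+\zeta_0\,(\nu_R+\ep m_0/r),\qquad\omega^0=\zeta_0\,\omega_R,
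\end{equation}
and define $\alpha,\beta$ by \eqref{eq:quadsw}.

\begin{lemma}\label{lem:initial}
The resulting metric is $C^2$ on $\R\times\R^3$. On $B$ we have
\begin{align*}
X&=\ep\,(\rho+O(\ep)\sigma),&p&=\ep^2(P+O(\ep)\sigma^2),\\
j&=O(\ep^2)\,\vp\sigma,&S&=2\ep^2s\,(F+O(\ep)\sigma).
\end{align*}
Here $O(\ep^k)$ denotes a regular function of that size in every $C^l(s,w)$. In particular, for small $\ep$, the functions $X$, $p$, $D$ are comparable to $\ep\sigma$, $\ep^2\sigma^2$, $\ep^2s\sigma$ respectively.
\end{lemma}

\begin{proof}
Near $\partial B$ we have $\nu^0-\nu_R=O(\ep)\sigma^3$ and $\omega^0=\omega_R$. The quadratic expressions in \eqref{eq:quadsw} are $O(\ep^2)$, and near $\partial B$ they differ from their vacuum values by $O(\ep^2)\sigma^2$. Since $\sigma_s$ and $\sigma_w$ are nonzero constants, integration gives $\alpha,\beta=O(\ep^2)$ on $B$. It also gives $\alpha-\alpha_R=O(\ep^2)\sigma^3$ and $\beta-\alpha_R=O(\ep^2)\sigma^3$ near $\partial B$. Thus the metric is $C^2$.

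The right sides of \eqref{eq:p}--\eqref{eq:j} vanish for the vacuum end. Subtracting them near $\partial B$, we obtain $p=O(\ep^2)\sigma^2$ and the formulas for $X$ and $j$. The $w$-component of \eqref{eq:S} now gives the formula for $p$, and its $s$-component gives the formula for $S$.
\end{proof}

Off $\Gamma$ we will use the ratio
\[
\Lambda=\tau_z/\nu_z=\vp e^{-2\nu}\omega_w/\nu_w .
\]
Call $(\nu,\omega)$ \emph{admissible} if it differs from $(\nu^0,\omega^0)$ by regular functions compactly supported in $B^\circ\setminus\{\vp=0\}$, and if the following conditions hold.
\begin{itemize}
\item[(A1)] $\nu_w\ne0$ on $B\setminus\Gamma$. Near $\Gamma$ we have $\nu=\ep\Phi$ and $\omega=-c\,G^2$, where $c$ is regular and $c\ge0$ on $\Gamma$.
\item[(A2)] $X>0$ and $D/s>0$ in $B^\circ$.
\item[(A3)] $|j|\le10^{-2}X$, $D\le10^{-4}X$, and $|\Lambda|\le10^{-2}$. Also $|\nu|$, $|\alpha|$, $|\beta|$, $|d\nu|$, $|\tau|$ are at most $1$.
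\end{itemize}
The pair \eqref{eq:initial} is admissible for small $\ep$, with $\Lambda=O(\ep)$. By \eqref{eq:j} and (A1), an admissible pair has $j\ge0$ on $\Gamma$.

Each of the next two lemmas produces a family of new pairs, marked with a tilde. Here $o(1)$ denotes a function which is supported in a fixed compact subset of $B^\circ$ and tends to zero uniformly along the family. The rate may depend on the given pair and cutoff. The constant $C$ depends only on $\Phi$. Derivatives of metrics are taken in Cartesian coordinates.

Both lemmas start from an admissible pair and a regular cutoff $0\le\zeta\le1$ with compact support in $B^\circ\setminus\{\vp=0\}$. We put
\[
\mathcal A=\zeta\sqrt{XD}.
\]
In both cases the new pairs will satisfy (A1), (A2), and
\begin{equation}\label{eq:common}
\begin{gathered}
|\tilde g-g|+|\partial(\tilde g-g)|+|\tilde p-p|=o(1),\qquad|\partial^2(\tilde g-g)|\le C\mathcal A+o(1),\\
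|\tilde\jmath-j|\le\mathcal A+\vp\,o(1),\qquad|\tilde X-X|\le|\Lambda|\mathcal A+o(1),\\
|\tilde\Lambda-\Lambda|\le C\ep^{-1}\mathcal A+o(1).
\end{gathered}
\end{equation}

We record one observation that applies to both. Near the axis $\nu,\omega,\alpha$ will not change, and $\tilde y-y$ will solve the homogeneous equation $(\tilde y-y)_s=q_{\vp\vp}(\tilde y-y)$. So if $\tilde y-y$ is small in $C^2$ away from the axis, it is small near the axis together with its $s$-derivatives and two $z$-derivatives. The resulting errors in $j$ and $S$ are $\vp\,o(1)$ and $s\,o(1)$. By (A2), an error $s\,o(1)$ is also $D\,o(1)$. It therefore suffices to make the computations away from the axis.

\begin{lemma}\label{lem:corr}
Suppose that $\zeta$ vanishes near $\Gamma$. Then there are new pairs satisfying (A1), (A2), \eqref{eq:common}, and
\[
\big(1-0.6\,\zeta^2+o(1)\big)D\le\tilde D\le\big(1-0.4\,\zeta^2+o(1)\big)D .
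\]
\end{lemma}

\begin{proof}
Let $\vartheta$ be a $2\pi$-periodic variable, and let $\langle\cdot\rangle$ denote the mean over $\vartheta$. The oscillations that we wish to add to $j$, $X$, and $S$ are
\[
j'=\mathcal A\cos\vartheta,\qquad X'=-\Lambda j',\qquad S'=S_*(X+X',j+j')-\langle S_*(X+X',j+j')\rangle .
\]
Define $\omega_2,\nu_2,\alpha_2$, functions of $(x,\vartheta)$ with mean zero, by
\begin{gather*}
\partial_\vartheta^2\omega_2=-16\pi e^{2\alpha}j'/\vp,\qquad\partial_\vartheta^2\nu_2=4\pi e^{2\alpha-2\nu}X',\\
\partial_\vartheta^2\alpha_2=-8\pi e^{2\alpha-2\nu}\big(S'-2\vp(\nu_\vp X'+\tau_\vp j')\big).
\end{gather*}
They are supported in $\operatorname{supp}\zeta$, and their second $\vartheta$-derivatives are bounded by $C\mathcal A/\vp$, $C\mathcal A$, $C\mathcal A$ respectively. For large $k$ put $\vartheta=k\vp$ and
\[
\tilde\omega=\omega+k^{-2}\omega_2,\qquad\tilde\nu=\nu+k^{-2}\nu_2+k^{-3}\nu_3,
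\]
with $\nu_3$ still to be chosen. Write $\mathcal O(k^{-n})$ for a function whose derivative $\partial_\vp^a\partial_z^b$ is $O(k^{a-n})$ for all $a,b$.

The coefficient of $k^{-1}$ in $\tilde q_{\vp z}-q_{\vp z}$ is $2\nu_z\partial_\vartheta\nu_2-\frac12\vp e^{-2\nu}\tau_z\partial_\vartheta\omega_2$. It vanishes, because $\nu_zX'+\tau_zj'=0$. Therefore
\[
\tilde q_{\vp z}-q_{\vp z}=k^{-2}(2\nu_z\partial_\vartheta\nu_3+\mathcal R)+\mathcal O(k^{-3}).
\]
Here $\mathcal R$ is linear in $\nu_2$, $\omega_2$ and their derivatives, has mean zero, and is odd in $z$. On $\operatorname{supp}\zeta$ we have $\nu_z=2z\nu_w$ with $\nu_w\neq0$. So there is a periodic $\nu_3$, regular in $x$ and supported in $\operatorname{supp}\zeta$, with
\[
\vp\,(2\nu_z\partial_\vartheta\nu_3+\mathcal R)=\partial_z\alpha_2 .
\]
Integration in $z$ keeps $\vartheta$ fixed. The first equation of \eqref{eq:quad} thus gives
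\[
\tilde\alpha=\alpha+k^{-2}\alpha_2+\mathcal O(k^{-3}).
\]

Next, put $q_2=4\nu_\vp\nu_2-\vp e^{-2\nu}\tau_\vp\omega_2$. Then
\[
\tilde q_{\vp\vp}-q_{\vp\vp}=k^{-1}\partial_\vartheta q_2+\mathcal O(k^{-2}),\qquad\tilde q_{zz}-q_{zz}=\mathcal O(k^{-2}).
\]
Hence $\tilde y-y-2k^{-2}\vp y\,q_2$ solves a linear equation in $\vp$ with source $\mathcal O(k^{-2})$ and zero initial data. It is therefore $O(1/k)$ in $C^2$, and so, up to an error $O(1/k)$ in $C^2$,
\[
\tilde\beta=\beta+k^{-2}(\vp q_2-\alpha_2).
\]
This proves the bounds on $\tilde g-g$.

In \eqref{eq:p}--\eqref{eq:S}, only second $\vp$-derivatives of the perturbation survive as $k\to\infty$. Up to $o(1)$, we find $\tilde p=p$, $\tilde X=X+X'$, $\tilde\jmath=j+j'$, and
\[
\tilde p_\vp-p_\vp=\frac{e^{2\nu-2\alpha}}{16\pi\vp}\,\partial_\vartheta^2(\vp q_2-2\alpha_2)=\frac{S'}\vp-\nu_\vp X'-\tau_\vp j' .
\]
By \eqref{eq:S}, $\tilde S=S+S'+s\,o(1)$. Therefore
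\[
\tilde D=D-\big(\langle S_*(X+X',j+j')\rangle-S_*(X,j)\big)+s\,o(1).
\]
The second derivative of $S_*$ in the direction $(-\Lambda,1)$ is
\[
\frac2X\,\frac{(1+\Lambda j/X)^2}{(1-4j^2/X^2)^{3/2}} .
\]
By (A3), along the segment in question this is within ten percent of $2/X$. So the difference in parentheses lies between $0.4\,\mathcal A^2/X$ and $0.6\,\mathcal A^2/X$, and $\mathcal A^2/X=\zeta^2D$.

Finally, $\nu_w$ and $\omega_w$ change by $O(k^{-2})$, and only on a compact set where $\nu_w\ne0$. This gives (A1) and $\tilde\Lambda-\Lambda=o(1)$.
\end{proof}

Lemma \ref{lem:corr} cannot be used on $\Gamma$. There we instead increase $j$ in a thin tube.

\begin{lemma}\label{lem:tube}
For any cutoff $\zeta$ as above, there are new pairs satisfying (A1), (A2), and \eqref{eq:common}, with the following properties. On $\{\zeta=0\}$ we have $\tilde D=(1+o(1))D$, and everywhere $0.4\,D\le\tilde D\le1.01\,D$. For each new pair there is a neighborhood $\mathcal N$ of $\Gamma$ such that $\tilde D\le0.8\,D$ on $\mathcal N\cap\{\zeta=1\}$.
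\end{lemma}

\begin{proof}
Fix a function $H\in C_c^\infty(\R)$ with $H(x)=x^2/2$ near $0$ and $-10^{-2}\le H''\le1$. Let $j_+=\sqrt{S(X-S)}$. Then
\begin{equation}\label{eq:jplus}
j_+^2-j^2=(X-S-S_*)\,D,
\end{equation}
so $|j|<j_+$ on $\operatorname{supp}\zeta$. Near $\Gamma$ define
\[
c_1=\frac{8\pi\,\zeta\,(j_+-j)}{\vp\,(e^{-2\alpha}G_\vp^2+e^{-2\beta}G_z^2)}\ge0 .
\]
For small $d>0$ put
\[
\tilde\nu=\nu,\qquad\tilde\omega=\omega-d^2c_1H(G/d).
\]
The change is supported in a tube of width $O(d)$ about $\Gamma$, and (A1) is preserved.

In this tube, the derivatives of order $n\le3$ of both $\omega$ and $\tilde\omega$ are $O(d^{2-n})$, by (A1). Hence the derivatives of order $n\le2$ of $\tilde q-q$ are $O(d^{2-n})$. By Lemma \ref{lem:Gamma} and compactness, the length of the intersection of the tube with a horizontal or vertical line tends to zero uniformly as $d\to0$. Integrating \eqref{eq:quad}, we conclude that $\tilde\alpha-\alpha$ and $\tilde\beta-\beta$ tend to zero in $C^2$. Since $\tau$ and $\tilde\tau$ are $O(d)$ in the tube, equations \eqref{eq:p}--\eqref{eq:S} show that $p$, $X$, and $S/s$ change by $o(1)$. They also give
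\[
\tilde\jmath=j+v\,(j_+-j)+\vp\,o(1),\qquad v=\tfrac12\zeta H''(G/d)\in\big[-\tfrac1{200},\tfrac12\big].
\]

We have $j\ge0$ on $\Gamma$. So in the tube, up to errors $o(1)$, we have $j_+-j\le\sqrt{XD}$ and
\[
\frac{j_+^2-\tilde\jmath^{\,2}}{j_+^2-j^2}=(1-v)(1+v\,x),\qquad x=\frac{j_+-j}{j_++j}\in[0,1].
\]
This ratio lies in $[1/2,\,1.005]$. It is at most $3/4$ where $v=1/2$, which is the case near $\Gamma$ wherever $\zeta=1$. By (A3), the factor $X-S-S_*$ in \eqref{eq:jplus} changes by a relative amount less than $10^{-3}$. This proves the assertions on $\tilde D$.

The bound $j_+-j\le\sqrt{XD}+o(1)$ gives the estimates for $\tilde\jmath$ and $\partial^2\tilde g$. It also gives $\vp c_1\le C\mathcal A+o(1)$ in the tube. Finally, $|H'(x)|\le C|x|$ and $|H(x)|\le Cx^2$, so
\[
|\tilde\omega_w-\omega_w|\le\big(Cc_1+o(1)\big)|G| .
\]
Dividing by $\nu_w=\ep G$ yields the estimate for $\tilde\Lambda$.
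\end{proof}

\section{Proof of Theorems \ref{thm:kerr} and \ref{thm:general}}

It suffices to prove Theorem \ref{thm:general}. Choose regular cutoffs $\zeta_n$, $n\ge1$, with compact supports exhausting $B^\circ\setminus\{\vp=0\}$, such that $\zeta_{n+1}=1$ on $\operatorname{supp}\zeta_n$. For a point $x$ of this open set, let $n(x)$ be the first $n$ with $\zeta_n(x)>0$.

We start from the pair \eqref{eq:initial}. At step $n$ we first apply Lemma \ref{lem:tube} with the cutoff $\zeta_n$. We then apply Lemma \ref{lem:corr} with a cutoff $\zeta\le\zeta_n$ which vanishes near $\Gamma$ and equals $\zeta_n$ outside the neighborhood $\mathcal N$. In both lemmas we go far enough along the family that each additive error $o(1)$ is at most $2^{-n}\ep^3\sigma^2$, and each factor $1+o(1)$ is within $2^{-n-10}$ of $1$. This is possible because the errors have compact support in $B^\circ$. A subscript $n$ denotes a quantity after step $n$.

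Step $n$ multiplies $D(x)$ by at most $(1+2^{-n-10})^2$ if $n<n(x)$, by at most $1.02$ if $n=n(x)$, and by at most $0.9$ if $n>n(x)$. So, as long as the pairs remain admissible,
\begin{equation}\label{eq:decay}
0<D_n(x)\le2\,D_0(x)\,(0.9)^{(n-n(x))_+}.
\end{equation}
The amplitudes $\mathcal A$ at $x$ vanish in the steps before $n(x)$. Suppose that $X\le2X_0$ so far. By Lemma \ref{lem:initial} and \eqref{eq:decay}, the sum of the amplitudes at $x$ in the steps after step $n$ is at most
\begin{equation}\label{eq:tail}
C\,\ep^{3/2}\,\vp\,\sigma\,(0.9)^{(n-n(x))_+/2}.
\end{equation}
In this section constants may also depend on the given end, but not on $\ep$ or $n$. Summing \eqref{eq:common}, we obtain in turn
\begin{equation}\label{eq:bounds}
|j_n|\le C\ep^{3/2}\vp\sigma,\quad|\Lambda_n|\le C\ep^{1/2},\quad|X_n-X_0|\le C\ep^2\sigma,\quad|p_n-p_0|\le C\ep^3\sigma^2 .
\end{equation}
The metric changes by at most $C\ep^3$ in $C^1$. The same bounds hold in the middle of each step. If $\ep$ is small, they imply (A3) and $X\le2X_0$. By induction, the construction continues for all $n$.

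The function $\vp\sigma$ tends to zero uniformly on $\{n(x)\ge n/2\}$ as $n\to\infty$. So \eqref{eq:tail} tends to zero uniformly on $B$. By \eqref{eq:common}, the metrics $g_n$ converge in $C^2$ to a metric $g$, which equals the given end outside $B$. The Einstein tensors converge uniformly. The limit therefore has the form given in Proposition \ref{prop:reduce}, with continuous $p,X,j,S$.

By \eqref{eq:decay} the limit has $D=0$. It is thus a perfect fluid solution, with $\mu$ and $u$ given by \eqref{eq:fluid}. By \eqref{eq:bounds} and Lemma \ref{lem:initial}, $\mu$ is comparable to $\ep\sigma$ and $p$ is comparable to $\ep^2\sigma^2$. The speed of $u$ relative to $\e_0$ is $|j|/(X-S)\le C\ep^{1/2}\vp$. In particular $u$ is continuous in $B^\circ$, including on the axis.

Equation \eqref{eq:S} holds in the limit in the sense of distributions. Since $|S|\le C\ep^2s\sigma$, it expresses $dp$ as a continuous one-form which vanishes outside $B^\circ$. Hence $p\in C^1(\R^3)$, and \eqref{eq:S} is the Euler equation. Undoing the rescaling, and recalling that $\ep=M/(m_0R)$, completes the proof. \qed

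\begin{rmk}
Each $g_n$ is smooth in the interior of the star. Its stress tensor is that of two interpenetrating streams with a common pressure. Smoothness is lost only in the limit, where the two streams are traded for differential rotation of a single fluid.
\end{rmk}

\begin{cor}
Let $M>0$ and let $c_2,c_4,\dots$ be real numbers with $\limsup|c_l|^{1/l}<\infty$. Then there is a fluid star whose exterior is the static Weyl metric with
\[
\nu=-\frac Mr+\sum_{l=2,4,\dots}\frac{c_l\,P_l(\cos\theta)}{r^{l+1}},
\]
where $P_l$ is the Legendre polynomial of degree $l$. In particular, a fluid star of given mass can have any quadrupole moment, of either sign.
\end{cor}

\begin{proof}
The series defines a regular harmonic function for large $r$. With $\omega=0$, and with $\alpha=\beta$ obtained from \eqref{eq:quad}, it gives a vacuum end of mass $M$. Apply Theorem \ref{thm:general}.
\end{proof}

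\end{document}
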